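\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}\def\E{{\mathbb E}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\cB{{\cal B}}\def\cH{{\cal H}}\def\cM{{\cal M}}\def\cN{{\cal N}}
\def\cR{{\cal R}}\def\cU{{\cal U}}\def\cV{{\cal V}}
\def\ch{{\rm ch}}\def\ph{{\rm ph}}\def\hol{{\rm hol}}\def\ad{{\rm ad}}
\def\Pic{{\rm Pic}}\def\Th{{\rm Th}}\def\Res{\mathop{\rm Res}}
\def\vir{{\rm vir}}\def\red{{\rm red}}
\def\la{\langle}\def\ra{\rangle}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill\vrule height6pt width6pt depth0pt \bigskip}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{lm}[thry]{Lemma}

\begin{document}
\title{Higher rank instantons, cyclic covers, and the topological nature of Donaldson type invariants of definite 4-manifolds}
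\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Teleman constructed Donaldson type invariants of negative definite 4-manifolds, and asked whether they carry differential topological information. We show that all the invariants he defines are topological. The main case is the 4-dimensional moduli space, containing two circles of reductions, over a manifold with the homology of a class VII surface with $b_2=2$. We prove that its signature always vanishes, and that its homology class relative to the reductions is a homotopy invariant. The proof uses a residue relation on a moduli space of rank 3 instantons, and congruences obtained from instantons of prime rank.

In the second part we prove that the virtual class of an isolated compact set of irreducible flat $SU(2)$-connections on a closed oriented 4-manifold is a homeomorphism invariant. In particular the Furuta--Ohta invariant does not depend on the smooth structure.
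\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The purpose of this article is to decide whether the instanton invariants of negative definite 4-manifolds see the smooth structure. When $b_+=0$, reducible instantons persist for every metric, and classical Donaldson theory does not apply. Invariants have nevertheless been constructed by Furuta and Ohta \cite{FO} and by Teleman \cite{Te1}. Teleman asked whether his invariants contain new differential topological information or are purely topological.

We recall the three constructions, together with our result for each of them. All 4-manifolds are smooth, closed, connected and oriented.
\\ \\
1. Suppose that $H_1(M,\Z)\simeq\Z$ and $b_2(M)=b_-(M)=2$. Let $(e_1,e_2)$ be a basis of $H^2(M,\Z)$ with $e_i\cdot e_j=-\delta_{ij}$, and let $E$ be the Hermitian 2-bundle with $c_1(E)=e_1+e_2$, $c_2(E)=0$. For a generic metric the instanton moduli space $\cM$ is a closed oriented 4-manifold containing two circles of reductions. This is the space used in \cite{Te3} to produce curves on class VII surfaces. Two invariants are attached to it in \cite[\S4.2.2]{Te1}: its signature $\theta(M)$, and the class
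$$[\cM^*]\in H_4(\cB^*,\cV^*;\Q)\simeq\Q^4\ .$$
Here $\cB^*$ is the space of gauge classes of irreducible connections, and $\cV^*$ is a punctured normal neighborhood of the reduction loci. We prove that {\it $\theta(M)$ always vanishes, and $[\cM^*]$ is an invariant of the oriented homotopy type of $M$} (Theorem \ref{main}). We compute this class explicitly.
\\ \\
2. Suppose that $M$ has the integral homology of $S^1\times S^3$, and its infinite cyclic cover has that of $S^3$. The Furuta--Ohta invariant $\lambda_{FO}(M)$ is one quarter of the virtual number of irreducible instantons in the trivial $SU(2)$-bundle \cite{FO}, \cite{RS}. It extends the Casson invariant, so it is far from trivial. We prove that {\it $\lambda_{FO}$ is a homeomorphism invariant} (Corollary \ref{FO}). This follows from a theorem about flat connections on arbitrary 4-manifolds (Theorem \ref{flat}).
\\ \\
3. Let $M$ be any negative definite 4-manifold. Suppose that $c_1(E)$ is, modulo torsion, the sum of the vectors of an orthonormal basis, and that $c_2(E)<0$. Then the Uhlenbeck compactification contains no reduction, and one obtains the low energy invariants of \cite[\S4.2.1]{Te1}. {\it All these invariants vanish} (Theorem \ref{low}).
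\\

This answers Teleman's question for all the invariants defined in \cite{Te1}. We make no claim about possible extensions to non-compact moduli spaces with reductions.

The closest earlier work concerns the third construction. Lobb and Zentner \cite{LZ} studied its zero-dimensional spaces of flat connections, and Zentner \cite{Z} proved that their count vanishes. Our proof of Theorem \ref{low} adapts the $PU(2)$-monopole argument of \cite{Z} and \cite{FL2}, and is included to complete the picture. To our knowledge the first two results are new, and they require different methods. Exotic definite 4-manifolds do exist \cite{LLP}, \cite{SS}; those examples are distinguished on indefinite finite covers.

The idea behind the first result is to regard the rank 2 moduli spaces as the reduction loci of a compact moduli space of rank 3 instantons. The links of these loci form a boundary, as in the arguments of Donaldson \cite{D}, Fintushel--Stern \cite{FS} and Pidstrigach--Tyurin \cite{PT}. This gives residue relations of the kind studied in \cite{GK}. The difficulty is that the loci meet along the abelian instantons, where secondary invariants appear. Section 1 sets up a calculus of equivariant forms which takes these into account.

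The rank 3 relations leave one relevant integer undetermined. In section 2 we identify it modulo every odd prime $p$, by studying the $\Z/p$-fixed points in a moduli space of rank $p$ instantons. These fixed points come from line bundles on the $p$-fold cyclic cover of $M$. In section 3 we solve the relations.

Section 4 is independent of the preceding ones. There we define a reduced virtual class of flat connections, which survives connected sums with $S^2\times S^2$, and apply stable smoothing theory. The freedom to change the positive subspace in this construction is inspired by Borisov and Joyce \cite{BJ}. The Appendix proves the version of the index theorem which we need.

\section{Framed instantons with diagonal holonomy}

\subsection{The moduli spaces and their charts}\label{charts}

In sections 1--3, $M$ and $e_1,e_2$ are as in the first construction above. Fix a metric, a base point $*$, a loop $\gamma$ through $*$ generating $H_1(M,\Z)$, and a closed 1-form $\varphi$ with $\int_\gamma\varphi=1$. Fix also closed 2-forms $\omega_i$ representing $e_i$; they need not be harmonic. For $I\subset\{1,2\}$ put $e_I=\sum_{i\in I}e_i$ and $\omega_I=\sum_{i\in I}\omega_i$.

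Let $E_{r,I}$ be the direct sum of a line bundle of Chern class $e_I$ and the trivial bundle of rank $r-1$. Let $Z_{r,I}$ be the space of unitary connections on $E_{r,I}$ with $F_A^+=0$, modulo the gauge transformations which are the identity at $*$. The determinant connection is not fixed. The group $U(r)$ acts by changing the framing, and the circle $\Pic$ of flat line bundles acts by tensor product.

The operator $\delta_A=d_A^*+d_A^+$ has index $2|I|(r-1)$. Its determinant line is orientable over the connected space of framed connections \cite{D}, and we fix an orientation. The instanton number of the trace-free part is $|I|(r-1)/2r<1$. There is therefore no bubbling, and $Z_{r,I}$ is compact.

We only use the cases $r\le3$ and $I=\{1\}$. If an instanton has a parallel line subbundle of class $l$, the Chern--Weil inequality for its complement gives
$$|I|-|l|^2\ge |e_I-l|^2/(r-1)\ ,\qquad |l|^2:=-l^2\ .$$
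In our cases this forces $l=e_K$ with $K\subset I$. The complement is then $E_{r-1,I\setminus K}$.

Let $\T\subset U(r)$ be the diagonal torus, with weights $x_1,\dots,x_r$. Its action factors through $T:=\T/S^1$. For a loop $\sigma:\R/\Z\to\T$ put
$$Z(\sigma):=\{(t,A)\in\R/\Z\times Z_{r,I}\ |\ \hol_\gamma(A)=\sigma(t)\}\ .$$
Its virtual dimension is $1+2|I|(r-1)$. Every stabilizer is an intersection of kernels of roots $x_a-x_b$. The fixed set $F$ is a disjoint union of circles parameterized by $t$. There is one circle for each ordered decomposition $I=\coprod_aK_a$, and on it the $a$-th line bundle has class $e_{K_a}$.

The space $Z(\sigma)$ is the compact zero set of an equivariant Fredholm section. Adding a finite dimensional representation $V$ which maps onto the cokernels, we obtain in the usual way (see \cite{Br}) a {\it chart} $(\cU,V,s)$. This is an oriented finite dimensional $T$-manifold $\cU$, parameterizing framed connections, with an equivariant map $s:\cU\to V$ such that $s^{-1}(0)=Z(\sigma)$.

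Along $F$ the weight zero part of the linearized equation is surjective, because $b_+=0$. At any other point the stabilizer lies in the kernel of a root. We can therefore take $V$ to be a sum of root representations, and then $\cU^T=F$. We also arrange that every root occurs, up to sign, in the normal bundle $\nu$ of each circle of $F$.

Denote by $\Th$ the pull-back by $s$ of an equivariant Thom form of $V$ with small support. It is compactly supported in $\cU$. For a subtorus $K$, the triple $(\cU^K,V^K,s)$ is a chart for the $K$-invariant moduli problem.

\subsection{Stationary forms}

We use $\T$-equivariant forms in the Cartan model. A form is {\it centered} if it depends only on the differences $x_a-x_b$, i.e. if it is a $T$-equivariant form. The {\it periods} of an odd form are its integrals over the circles of $F$; they are polynomials in the $x_a$. Define the ring
$$\cH:=\{\hbox{closed even forms on }\cU\}\big/\{d_\T\beta\ |\ \hbox{all periods of }\beta\hbox{ vanish}\}\ .$$
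There is a natural map $H^{\rm ev}_\T(\cU,F)\to\cH$.

Choose an invariant tubular neighborhood of $F$ and an invariant orthogonal connection on $\nu$. The horizontal lift of $\partial/\partial t$ is an invariant vector field $\partial$ near $F$, nowhere tangent to the orbits. A form is {\it stationary} if it is annihilated near $F$ by $\iota_\partial$ and $L_\partial$.

\begin{lm}\label{stat} $\cH$ is the even cohomology of the complex of stationary forms. The same holds with compact supports.
\end{lm}
\pf Near $F$, the radial homotopy operator $h$ preserves stationary forms and satisfies $1-{\rm pr}^*i^*=d_\T h+hd_\T$. If $\alpha$ is closed and even, $i^*\alpha$ is constant on each circle. Hence $\alpha-d_\T(\chi h\alpha)$ is stationary, where $\chi$ is an invariant cut-off function, and $h\alpha$ has no periods.

Suppose next that $\alpha=d_\T\beta$ is stationary and $\beta$ has no periods. Write $i^*\beta=dg$. Then $\beta-d_\T(\chi({\rm pr}^*g+h\beta))$ is a primitive of $\alpha$ which equals the stationary form $h\alpha$ near $F$. Finally, a stationary form has no periods.
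\qed

Suppose that $r=2$. The circle $T$ acts freely on $\cU\setminus F$, and this action admits a stationary connection. For a centered class $\alpha\in\cH$ of degree $2|I|$ put
$$\la\alpha\ra_I:=\int_{(\cU\setminus F)/T}\alpha\wedge\Th\ ,$$
using stationary representatives and the Cartan map of such a connection. In other degrees put $\la\alpha\ra_I=0$.

The integrand has top degree and has $\partial$ in its kernel, so it vanishes near $F$. For the same reason a stationary form gives no boundary term in Stokes' formula on a small sphere bundle around $F$. Thus $\la\alpha\ra_I$ is well defined once $\partial$ is given. It is independent of $\partial$ when $\alpha$ comes from $H^*_T(\cU,F)$.

\subsection{Tautological classes}

Suppose that $\sigma(t)={\rm diag}(e^{2\pi in_at})$, and let $\E$ be the universal bundle on $\cU\times M$. An invariant connection on $\E$ will be called {\it standard} if it satisfies two conditions. First, on $F\times\{*\}$ it is the trivial connection given by the framing. Second, on $F\times M$ it is a sum of line bundle connections with equivariant Chern forms
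\begin{equation}\label{standard}
x_a+n_a\,dt\wedge\varphi+\omega_{K_a}\ .
\end{equation}
(This fixes our sign convention for holonomy.) Using such a connection define
$$C_i:=-\int_M\ch(\E)\wedge\omega_i\ ,\quad X:=\int_M\ch(\E)\ ,\quad Y:=\int_M\ch(\E)\wedge\varphi\ .$$
The pull-back of $Y$ to $F$ vanishes. On $F\times M$, two standard connections differ on each line bundle by a multiple of $\varphi$ plus an exact form. The corresponding Chern--Simons forms produce no periods. Hence the classes of $C_i$, $X$ and $dt\,Y$ in $\cH$ do not depend on the standard connection.

Write $(\cdot)^{[k]}$ for the component of degree $k$, and put
$$\mu_i:=C_i^{[2]}\ \ (i\in I)\ ,\qquad W:=X+\frac12\sum_{i\in I}C_i\ ,\qquad
D_i:=\begin{cases}C_i-e^{\mu_i}&i\in I\\ C_i&i\notin I\ .\end{cases}$$
Let $\cR\subset\cH$ be the subring generated by the $x_a$ and the components of $C_i$, $X$, $dt\,Y$. Let $\cN\subset\cR$ be the ideal generated by the components of $D_1$, $D_2$, $W$ and $dt\,Y$.

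A simultaneous translation of the $x_a$ by $z$ multiplies these series by $e^z$. Since $W^{[0]}=0$, the following classes are centered: $W^{[2]}$, $W^{[4]}-x_aW^{[2]}$, and, for $i\in I$, $\mu_i-x_a$ and $D_i^{[4]}$.

The characteristic classes of $T\cU$ are defined in $\cH$ by using a connection which restricts along $F$ to the chosen connection on $\nu$ and the trivial one on $TF$. Let $\ph$ denote the Chern character of the complexification. The following result is proved in the Appendix.

\begin{pr}\label{index} There is a distinguished non-empty class of fields $\partial$, called normalized, with the following properties.
\begin{enumerate}
\item In $\cH$ one has
$$\ph(T\cU-V)\equiv1+\sum_{i\in I}\Big(2\sum_a\cosh(\mu_i-x_a)-2\Big)\quad{\rm mod}\ \cN\ .$$
\item Normalization is one real condition for each circle of $F$ and each pair of opposite roots. It involves only the adjoint bundle, and it is preserved by passing to the fixed locus of a subtorus. It can be achieved by adding a scalar 1-form to the connection on any non-zero parallel summand of the corresponding weight space of $\nu$.
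\item For $r=2$, the functional $\la\cdot\ra_I$ on $\cR$ is the same for all charts and all normalized fields. If $\sigma$ is constant, the field $\partial/\partial t$ on a product chart is normalized.
\end{enumerate}
\end{pr}
From now on $\partial$ is normalized.

\subsection{The rank 2 problems}\label{ranktwo}

Let $r=2$ and $(n_1,n_2)=(n,0)$, where $n\in\{0,2\}$. Let $\tilde\cM_I\subset Z_{2,I}$ be the framed moduli space with fixed determinant, defined by $\det\hol_\gamma=1$. Twisting by $\Pic$ gives an identification
\begin{equation}\label{su2}
Z(\sigma)=\{(t,A)\in\R/\Z\times\tilde\cM_I\ |\ \hol_\gamma(A)={\rm diag}(e^{\pi int},e^{-\pi int})\}\ .
\end{equation}

Put $u=\frac12(x_1+x_2)$, $x=x_2-x_1$ and $q_0=\frac14x^2$. We can choose the standard connection so that its first Chern form is $c=2u+n\,dt\wedge\varphi+\omega_I$ on all of $\cU\times M$. Let $q=\ch_2-c^2/4$ be one quarter of the Pontryagin form of the adjoint bundle, and put
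\begin{equation}\label{qforms}
q_i:=-\int_Mq\wedge\omega_i\ ,\qquad v:=\int_Mq\wedge\varphi\ ,\qquad
\rho_0:=\Big(\int_\gamma q\Big)\wedge v\ ,\qquad \rho_i:=q_i^2+\int_Mq\wedge\omega_i\wedge\omega_I\ .
\end{equation}
From $\ch_3=c^3/24+cq/2$ and $\int_Mq=-|I|/4$ one obtains
\begin{equation}\label{rk2}
\begin{gathered}
\mu_i=u+q_i\ \ (i\in I)\ ,\qquad C_i^{[2]}=q_i\ \ (i\notin I)\ ,\qquad W^{[2]}=\pm\frac n2\,dt\,v\ ,\\
Y^{[1]}=v\ ,\qquad Y^{[3]}=uv+\frac12\int_Mq\wedge\omega_I\wedge\varphi\ ,\\
D_i^{[4]}=-\frac12\rho_i\pm\frac n2\,dt\int_Mq\wedge\varphi\wedge\omega_i\ \ (i\in I)\ .
\end{gathered}
\end{equation}

\begin{lm}\label{sym}
\begin{enumerate}
\item $\la\cdot\ra_I$ is invariant under the substitution $(x,dt)\mapsto(-x,-dt)$ which fixes the forms obtained from $q$ by integration over $M$.
\item If $n=0$, $\la\cdot\ra_I$ vanishes on all centered polynomials in the $x_a$ and the components of $C_i$ and $X$.
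\item Up to sign, $\la dt\,v\,x\ra_{\{1,2\}}$ has the same value for $n=0$ and for $n=2$.
\item In $\cH$ one has $\rho_i=q_i^2-q_0$ for $i\in I$, and $\rho_0=\pm\frac n2\,dt\,v\,x$.
\end{enumerate}
\end{lm}
\pf 1. In (\ref{su2}) apply $t\mapsto-t$ together with a Weyl element of $SO(3)$. This map lifts to the adjoint universal bundle. It reverses the orientation of the $t$-circle and that of the $T$-orbits. Since $SO(3)$ is connected, it preserves the orientation of the determinant line and that of $SU(2)$. So it preserves the virtual orientation of the quotient, and we apply Proposition \ref{index}.

2. All choices can be made independent of $t$, so the integrand has no $dt$-component.

3. The form $vx$ defines a class relative to $F$. Both numbers are the virtual integral of this class over the $T$-quotient of the fibre $t=0$. That fibre is the same moduli problem in the two cases.

4. The form $-\omega_i\wedge\omega_I$ and the Dirac current at $*$ differ by $d\beta$, where $\beta$ is a current of degree 3. Adding a closed form we may suppose that $\int_M\varphi\wedge\beta=0$. By (\ref{standard}), $\int_Mq\wedge\beta$ then has no periods, which gives the first formula. For the second, note that the bundle on $\cU\times\gamma$ is determined by the holonomy. Hence $\int_\gamma q$ is cohomologous to $\pm\frac n2x\,dt$. The product of $v$ with any form has no periods.
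\qed

\subsection{A residue relation in rank 3}

Take now $r=3$, $I=\{1,2\}$ and $(n_1,n_2,n_3)=(2,0,0)$. The virtual dimension of $Z(\sigma)$ is 9. For $a<b$ let $c$ be the third index, and let $K_{ab}\subset T$ be the circle on which $x_a=x_b$.

A $K_{ab}$-fixed instanton is the sum of an instanton on $E_{2,J}$, for some $J\subset I$, and a line bundle of class $e_{I\setminus J}$. The line bundle is a regular solution determined by $t$. The fixed problem is therefore a disjoint union of four problems of section \ref{ranktwo}. We call it the {\it block} $ab$. One has $n=2$ on the blocks 12 and 13, and $n=0$ on the block 23.

On the block $ab$ put $u=\frac12(x_a+x_b)$, $x=x_b-x_a$ and $U=u-x_c$. A centered class restricts to a polynomial in $U$ whose coefficients are centered rank 2 classes. Marking rank 2 classes with a prime, we have
\begin{equation}\label{restr}
\begin{gathered}
\mu_i=u+q_i\ ,\ D_i=D_i'\ \ (i\in J)\ ,\qquad \mu_i=x_c+q_i\ ,\ C_i=e^{x_c}+C_i'\ \ (i\notin J)\ ,\\
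Y=Y'\ ,\qquad W=W'+\frac12\sum_{i\notin J}C_i'\ .
\end{gathered}
\end{equation}
In particular $\cN$ restricts into $\cN'[U]$.

Let $N$ be the virtual normal bundle of the block, with the complex structure for which $K_{ab}$ acts by the weight $U$. Its Chern character is the part of $\ph(T\cU-V)$ which is proportional to $e^U$. Hence Proposition \ref{index} gives
\begin{equation}\label{euler}
e(N)\equiv(U^2-q_0)^{2-|J|}\prod_{i\in J}(U+q_i)\quad{\rm mod}\ \cN'[U]\ .
\end{equation}
Let $\Res$ denote the coefficient of $U^{-1}$ in an expansion in decreasing powers of $U$.

\begin{pr}\label{res} For every centered class $\alpha\in\cR$ of degree 6 one has
$$\sum_{ab}\sum_{J}\pm\Big\la\Res\frac{\alpha}{e(N)}\Big\ra_J=0\ ,$$
where the signs depend only on $ab$ and $J$.
\end{pr}
\pf Choose stationary representatives. Remove from $\cU$ a small polydisc bundle around $F$, defined by the three weight spaces of $\nu$. Then remove thin disjoint invariant tubes around what remains of the three submanifolds $\cU^{K_{ab}}$. Near $F$ we take these tubes linear, hence invariant under the flow of $\partial$. The torus $T$ acts freely on the complement, with a stationary connection. Apply Stokes' formula to the closed form induced by $\alpha\wedge\Th$ on the quotient.

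The boundary of the polydisc bundle contributes nothing, because $\partial$ is tangent to it. The other boundary pieces are the projective bundles $\P(N^+)$ over the rank 2 quotients, where $N^+$ is the normal bundle of $\cU^{K_{ab}}$. On each piece, replace $\alpha\wedge\Th$ by the pull-back of its restriction to $\cU^{K_{ab}}$, and replace the connection by one induced by a linear connection on $N^+$. Both changes have stationary transgression forms, so they do not affect the integral.

Integration over the projective fibres now gives $\Res(\alpha\wedge\Th/e(N^+))$. The restriction of $\Th$ is the product of $e(V/V^{K_{ab}})$ and the Thom form of the rank 2 chart. This yields the stated terms. The sign is constant on each of them, because the space of block diagonal connections of a given type is connected.
\qed

\section{Instantons of prime rank and cyclic covers}

In this section $I=\{1\}$. Our goal is to choose $\omega_1,\omega_2$, in a homotopy invariant way, so that $\la q_2\ra_{\{1\}}=0$.

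\subsection{Two invariants of a lifted homology class}

Let $\tilde M$ be the infinite cyclic cover of $M$, with deck transformation $\tau$. Write $\varphi=df$ on $\tilde M$, where $f$ vanishes at a lift of $*$. The map $\tau-1$ is surjective on the finitely generated $\Z[\tau^{\pm1}]$-module $H_1(\tilde M,\Z)$, hence bijective. It follows that $H_2(\tilde M,\Z)\to H_2(M,\Z)$ is onto.

Let $p$ be an odd prime and $M_p$ the $p$-fold cyclic cover. Since $\tau^p-1=(\tau-1)^p$ is invertible on $H_1(\tilde M,\F_p)$, we have $b_1(M_p)=1$. The Euler characteristic and the signature are multiplicative, so $M_p$ is negative definite with $b_2=2p$.

By Donaldson's theorem \cite{D} the lattice of $M_p$ is standard. By the Lefschetz formula $\tau$ has trace zero on it. So there is an orthonormal basis consisting of two free orbits. The sum of each orbit is the pull-back of a class of square $-1$, and these two classes are orthogonal. Hence there is a class $\varepsilon_p$ of square $-1$ such that $\sum_k\tau^k\varepsilon_p$ is the pull-back of $e_1$. It is unique up to torsion and deck transformations. For $b\in H_2(\tilde M,\Z)$ with $e_1(b)=0$ define
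$$w_p(b):=\sum_{k\in\Z/p}k\,(\tau^k\varepsilon_p)(b)\in\Z/p\ .$$
This depends only on the homotopy type.

The second invariant comes from gauge theory. Let $B=\T/S^1$, regarded now as a space of holonomies, and let
$$Z^B:=\{A\in Z_{r,\{1\}}\ |\ \hol_\gamma(A)\in\T\}/\Pic\longrightarrow B\ .$$
As in section \ref{charts} this space has a chart $(\cU,V,s)$. We take it equivariant for the normalizer of $\T$, and such that ${\rm pr}:\cU\to B$ is a submersion. It pulls back to a chart of $Z(\sigma)$ for every loop $\sigma$. The fixed set $F$ consists of $r$ copies $F_a$ of $B$, where $a$ is the index of the line bundle of class $e_1$.

Represent $b\in H_2(\tilde M,\Z)$ by a connected surface $\Sigma\to\tilde M$ through the base point. The integral $U(r)$-equivariant class
$$m_b:=\ch_2(\E)/[\Sigma]=e_1(b)\,c_1(\E_*)-c_2(\E)/[\Sigma]$$
is pulled back from the space of framed connections on $\Sigma$. Framed flat line bundles on $M$ are canonically trivial on $\tilde M$. Therefore restriction to $\Sigma$ is $\Pic$-invariant, and $m_b$ is defined on $\cU$. For the same reason each $F_a$ is mapped to a single framed connection on $\Sigma$, at which $m_b$ restricts to $e_1(b)x_a$. So if $e_1(b)=0$, the class $m_b$ has a canonical lift to the cohomology of $(\cU,F)$, equivariant for the normalizer of $\T$.

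Suppose that $e_1(b)=0$ and $r=2$. Integration of $m_b\wedge\Th$ over the fibres of $(\cU\setminus F)/T\to B$ gives a class in $H^1(B,\Z)=\Z$. We call it $d(b)$. Thus, for every loop $\sigma$,
\begin{equation}\label{db}
\la m_b\ra_{\{1\}}=\pm\deg(\sigma:S^1\to B)\,d(b)\ .
\end{equation}

\begin{lm}\label{compare} Let $\tilde\omega$ be a compactly supported closed form on $\tilde M$ dual to $b$, where $e_1(b)=0$, and let $\omega$ be its push-forward to $M$. For $r=2$, $n=2$ one has
$$\Big\la\int_M\ch_2(\E)\wedge\omega\Big\ra_{\{1\}}=\pm2\,d(b)\pm2\int_{\tilde M}f\,\tilde\omega\wedge\omega_1\ ,$$
with signs independent of $b$ and $\tilde\omega$.
\end{lm}
\pf On $F\times\tilde M$, subtracting $n_a\,dt\wedge df$ from the Chern forms (\ref{standard}), by means of the primitives $-n_af\,dt$, gives a framed connection independent of $t$. The Chern--Weil form of such a connection represents the relative class $m_b$. The Chern--Simons form comparing the two connections has period $\pm2\int f\,\tilde\omega\wedge\omega_1$ on the circle where the first line bundle has class $e_1$. Its period on the other circle is zero.

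It remains to evaluate the class $d(\chi\,dt)$, where $\chi$ is a cut-off function around one circle. By Stokes' formula the result is $\pm\int_{\P(\nu)}dt\wedge e(V)$. This is $\pm1$, because $\nu-V$ has complex rank 1.
\qed

In particular $d$ is additive. Fix $b_1\in H_2(\tilde M,\Z)$ with $e_1(b_1)=1$. For $b=(\tau-1)b_1$ we can take $\omega=0$ in the lemma, and the integral is $\pm1$. Therefore
\begin{equation}\label{shift}
d((\tau-1)b_1)=\pm1\ ,\qquad w_p((\tau-1)b_1)=\pm1\ .
\end{equation}

\subsection{The congruence}

\begin{pr}\label{cong} If $e_1(b)=0$ and $d(b)=0$, then $w_p(b)=0$ for every odd prime $p$.
\end{pr}
\pf Take $r=p$ and $\zeta=e^{2\pi i/p}$. Let $C\simeq\Z/p$ be the group of cyclic permutation matrices, and put $G=\T\rtimes C$. Write $m=m_{b_1}$ and
$$\kappa:={\rm pr}_!(m_b\,m^{p-1}\,\Th)\in H^2_G(B,\Z)\ .$$
Localization at the $p$ fixed points of $\T$ in a fibre gives
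\begin{equation}\label{one}
{\rm pr}_!(m^{p-1}\,\Th)=\pm\sum_a\frac{x_a^{p-1}}{\prod_{a'\ne a}(x_a-x_{a'})}=\pm1\ .
\end{equation}
The signs of the $p$ terms agree because $C$ preserves the orientation.

The group $C$ fixes the points $g_0=[1]$ and $g_1=[{\rm diag}(\zeta^k)]$ of $B$. Let $\kappa_0,\kappa_1\in H^2(BC,\Z)=(\Z/p)z$ be the restrictions of $\kappa$ to them. We show that $\kappa_0=0$, that $\kappa_1=\pm w_p(b)z$, and that $\kappa_0=\kappa_1$.
\\ \\
1. The moduli problem over $g_0$ and the classes $m$, $m_b$ are $U(p)$-equivariant. So $\kappa_0$ comes from $H^2(BU(p),\Z)$. It vanishes because $C\subset SU(p)$.
\\ \\
2. A generator of $C$ conjugates ${\rm diag}(\zeta^k)$ into $\zeta\,{\rm diag}(\zeta^k)$. Hence a $C$-fixed point over $g_1$ is an instanton with an isomorphism onto its tensor product with a flat line bundle of order $p$. At the base point this isomorphism is the cyclic permutation.

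On $M_p$ it becomes a parallel automorphism with simple eigenvalues $\zeta^k$. Its eigenlines $L_k$ are permuted cyclically by $\tau$. Their Chern classes add up to the pull-back of $e_1$, and comparison of $\ch_2$ shows that each has square $-1$. So $c_1(L_k)=\tau^{\pm k}\varepsilon_p$ modulo torsion. Since $b_1(M_p)=1$ and the holonomy is prescribed, there are finitely many fixed points. At each of them $m_b$ restricts to
$$\sum_kk\,c_1(L_k)(b)\,z=\pm w_p(b)z\ ,$$
with the same sign at all points.

By the localization theorem with $\F_p$-coefficients, $m_b\mp w_p(b)z$ is killed by a power of $z$ in a neighborhood of the compact fibre of $Z^B$. As $z$ is not a zero divisor in $H^*(BC,\F_p)$, formula (\ref{one}) gives $\kappa_1=\pm w_p(b)z$.
\\ \\
3. The class $\phi:=m_b\,m^{p-1}\,\Th$ has a canonical lift with compact support in $\cU\setminus F$. Every $\T$-stabilizer there lies in the kernel of a root. So a neighborhood of the support admits a $G$-map to the unit sphere $S$ of a representation $V'$, a sum of copies of the space of off-diagonal matrices. Let $\tilde\kappa\in H_G^{\rm odd}(B\times S,\Z)$ be the push-forward of $\phi$. Its integral over $S$ is $\kappa$.

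Let $\Theta$ be the graph with two vertices and $p$ edges joining them, permuted by $C$. Map it equivariantly to $B$ using a path from $g_0$ to $g_1$. We claim that the image of $\tilde\kappa$ vanishes in
$$H^{\rm odd}_\T(\Theta\times S,\Z)=H^1(\Theta,\Z)\otimes\Z[x_1,\dots,x_p]/(e(V'))\ .$$
Evaluate it on a loop $\sigma$. The polynomial $e(V')$ is a product of roots, so the quotient ring injects into the product of its localizations at the primes $(x_a-x_{a'})$. After localizing at such a prime, the push-forward can be computed on the fixed locus of the kernel of this root, with $\phi$ divided by the normal Euler class.

This locus is a union of rank 2 problems of types $\{1\}$ and $\emptyset$. The fixed locus in $S$ is a sphere on which the residual circle acts freely, with quotient a projective space. Pairing with the powers of its hyperplane class, we see that the push-forward is determined by numbers of the form $\la m_b\beta\ra$. Here $\beta$ is an ordinary cohomology class on the rank 2 quotient, with coefficients in the field of rational functions of the remaining variables, and its term of degree zero is constant for each problem. For the type $\emptyset$ the virtual dimension is zero, so these numbers vanish. For the type $\{1\}$ it is 2, so by (\ref{db}) they are multiples of $d(b)=0$. This proves the claim.

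Consider now the spectral sequences $H^i(C,H^j_\T(\cdot))\Rightarrow H_G^{i+j}(\cdot)$ of $\Theta\times S$ and $\Theta$. By the claim, $\tilde\kappa|_{\Theta\times S}$ has filtration at least 1. Integration over $S$ vanishes in $\T$-equivariant cohomology, because $e(V')$ is not a zero divisor. It therefore induces zero on the spectral sequences, and raises the filtration. Thus $\kappa|_\Theta$ has filtration 2, which means that it is pulled back from $BC$. Hence $\kappa_0=\kappa_1$.
\qed

\begin{dt} A class $b\in H_2(\tilde M,\Z)$ is balanced if it projects to the Poincar\'e dual of $e_2$ and $w_p(b)=0$ for all odd primes $p$. The forms $(\varphi,\omega_1,\omega_2)$ are adapted if $\omega_2$ is the push-forward of a compactly supported closed form $\tilde\omega_2$ dual to a balanced class, and $\int_{\tilde M}f\,\tilde\omega_2\wedge\omega_1=0$.
\end{dt}

\begin{co}\label{adapted} Adapted forms exist, and they pull back to adapted forms under smooth orientation preserving homotopy equivalences. For adapted forms one has $\la q_2\ra_{\{1\}}=0$.
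\end{co}
\pf Let $b$ be any lift of the dual of $e_2$. By (\ref{shift}) we can write $b=b_0+k(\tau-1)b_1$ with $d(b_0)=0$. Then $b_0$ is balanced by Proposition \ref{cong}, and $w_p(b)\equiv\pm k$ mod $p$ for all odd $p$. So $b$ is balanced if and only if $d(b)=0$. The last statement now follows from Lemma \ref{compare} and, for $n=0$, from Lemma \ref{sym}.

For existence, choose $\tilde\omega_2$ dual to $b_0$, and add an exact form so that $\varphi\wedge\omega_2$ is not identically zero. Replacing $\omega_1$ by $\omega_1+d\beta$ changes $\int f\,\tilde\omega_2\wedge\omega_1$ by $-\int_M\varphi\wedge\omega_2\wedge\beta$, which can be any real number. Finally, an orientation preserving homotopy equivalence lifts to proper degree one homotopy equivalences of all cyclic covers, so it preserves both conditions.
\qed

\section{The invariants associated with the 4-dimensional moduli space}

\subsection{Solving the residue relations}

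\begin{pr}\label{solve} Suppose that the forms are adapted. Then, in all the problems of section \ref{ranktwo}, $\la\cdot\ra_I$ vanishes on the centered elements of $\cN$. Moreover, for $I=\{1,2\}$ and $n=2$,
$$\la\rho_0\ra_I=\la\rho_1\ra_I=\la\rho_2\ra_I=\la q_0\ra_I=0\ .$$
\end{pr}
\pf We apply Proposition \ref{res} to classes divisible by $x_1-x_3$. This factor equals $U-x/2$ on the block 12, and $-x$ on the block 13. We use (\ref{rk2})--(\ref{euler}) and Lemma \ref{sym} throughout. Recall that $\la\cdot\ra_J$ only sees degree $2|J|$, and that $N$ has rank $4-|J|$.
\\ \\
1. Take $\alpha=(x_1-x_3)(\mu_1-\mu_2)W^{[2]}$. On every block
$$W^{[2]}=\pm\frac n2\,dt\,v+\frac12\sum_{i\notin J}q_i\ .$$
The block 13 contributes nothing, for reasons of degree. The block 23 contributes nothing by Lemma \ref{sym}.2. On the block 12, the term $J=\{1,2\}$ is $\pm\la dt\,v\,(q_1-q_2)\ra$, which vanishes by Lemma \ref{sym}.1. For the same reason $\la dt\,v\ra_J=0$ when $|J|=1$. The relation reduces to
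$$\la q_2\ra_{\{1\}}=\pm\la q_1\ra_{\{2\}}\ .$$
Both sides vanish by Corollary \ref{adapted}. For $|J|=1$ the degree 2 part of $\cN'$ is spanned by $dt\,v$ and the class $q_i$ with $i\notin J$. So the first statement holds for $|J|\le1$. In steps 2 and 3 we have $\alpha\in\cN$, so only $J=\{1,2\}$ contributes.
\\ \\
2. Take $\alpha=(x_1-x_3)^2W^{[2]}$. It vanishes on the block 23, and has too high a degree on the block 13. On the block 12, $c_1(N)$ differs from $q_1+q_2$ by a multiple of $dt\,v$. We obtain
$$\la dt\,v\,(x+q_1+q_2)\ra=0\ .$$
By Lemma \ref{sym}, $\la dt\,v\,x\ra=0$ for both values of $n$, and $\la\rho_0\ra=0$.
\\ \\
3. Take $\alpha=(x_1-x_3)\beta$, where $\beta$ is $D_i^{[4]}$ or $W^{[4]}-x_1W^{[2]}$. The blocks 13 and 23 contribute nothing, as in step 1. The block 12 gives $\la\beta\ra=0$.

For $J=\{1,2\}$, the centered degree 4 part of $\cN'$ is spanned by these classes together with $dt\,v\,x$, $dt\,v\,q_i$ and $dt\,(Y^{[3]}-uv)$. The last two kinds have integral zero by Lemma \ref{sym}.1. This proves the first statement. By (\ref{rk2}) and Lemma \ref{sym} we also get
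\begin{equation}\label{qi2}
\la\rho_i\ra=\la q_i^2-q_0\ra=0\ .
\end{equation}
4. Put $P(y)=\prod_{a=1}^3(y-x_a)$ and take $\alpha=(x_1-x_3)\psi$, where
$$\psi:=\frac12\sum_{a<b}(x_a-x_b)^2-\frac12\big(P'(\mu_1)+P'(\mu_2)\big)+\frac32(\mu_1-\mu_2)^2$$
and $P'$ is the derivative. We may now compute modulo $\cN'$. On each block $\psi$ and $e(N)$ become polynomials in $U,q_0,q_1,q_2$, and the first term of $\psi$ is $U^2+3q_0$. The block 23 contributes nothing by Lemma \ref{sym}.2. The block 13, and the term $-x/2$ on the block 12, contribute nothing by Lemma \ref{sym}.1. It remains to compute $\Res(U\psi/e(N))$ on the block 12.

For $J=\emptyset$, discarding coefficients of positive degree, we have $\psi=U^2-U^2=0$. For $J=\{i\}$, discarding coefficients of degree larger than 2, we have
$$\psi=U^2-\frac12(2q_iU+U^2)+\frac32(U^2+2q_iU)=2U(U+q_i)\ ,\qquad e(N)=U^2(U+q_i)\ .$$
The quotient $U\psi/e(N)$ is constant, so it has no residue.

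For $J=\{1,2\}$ put $a=q_1+q_2$. By (\ref{qi2}) we may replace $q_i^2$ by $q_0$. Then
$$e(N)=U^2+aU+q_1q_2\ ,\qquad\psi=e(N)-2aU+4q_0-4q_1q_2\ ,$$
so the residue is $2a^2+4q_0-4q_1q_2=8q_0$. Hence $\la q_0\ra_{\{1,2\}}=0$.
\qed

\subsection{The signature and the relative class}

Let $I=\{1,2\}$. By \cite[\S\S2.2, 4.2.2]{Te1}, the image of $H^4(\cB^*,\cV^*;\Q)$ in $H^4(\cB^*,\Q)$ has the basis
\begin{equation}\label{basis}
\mu(\gamma)\mu(\lambda)\ ,\qquad\mu(*)+\mu(f_1)^2\ ,\qquad\mu(*)+\mu(f_2)^2\ ,
\end{equation}
where $\lambda$ generates $H_3(M,\Z)$ and $f_i$ is dual to $e_i$. The kernel is a line, the image of $H^3(\cV^*,\Q)$. The value of $[\cM^*]$ on this line is known: the link of each circle of reductions generates $H_3$ of the corresponding component of $\cV^*$, and $\mu(\gamma)$ has integral $\pm1$ on it \cite[\S4.1]{Te1}. We orient the determinant line so that this integral is $+1$ for the reductions of type $\{0,e_1+e_2\}$.

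The forms $\varphi,\omega_1,\omega_2$ determine real lifts of the classes (\ref{basis}), as follows. Over a smooth relative cycle $(Q,\partial Q)\to(\cB^*,\cV^*)$, the universal $SO(3)$-bundle reduces on $\partial Q\times M$ to a line bundle. By \cite[\S2.1]{Te1} this line bundle has a connection with Chern form
$$h+2\delta\wedge\varphi+\omega_1\pm\omega_2\ ,$$
where $h$ and $\delta$ are closed forms on $\partial Q$. Extend it to an $SO(3)$-connection on $Q\times M$. The forms $\rho_0,\rho_1,\rho_2$ defined by (\ref{qforms}) then vanish on $\partial Q$. By Stokes' formula their integrals do not depend on the choices. They define classes $[\rho_j]\in H^4(\cB^*,\cV^*;\R)$ which lift (\ref{basis}), up to the sign of the first class.

\begin{thry}\label{main} Let $M$ be a 4-manifold with $H_1(M,\Z)\simeq\Z$ and $b_2(M)=b_-(M)=2$.
\begin{enumerate}
\item One has $\theta(M)=0$. Equivalently, for every metric for which all instantons are regular, the 4-manifold $\cM$ is an oriented boundary.
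\item For adapted forms, the classes $[\rho_0]$, $[\rho_1]$, $[\rho_2]$ vanish on $[\cM^*]$.
\item The class $[\cM^*]\in H_4(\cB^*,\cV^*;\Q)$ is preserved by every orientation preserving homotopy equivalence which respects $e_1$, $e_2$ and $[\gamma]$.
\end{enumerate}
\end{thry}
\pf Choose adapted forms, and a metric for which all instantons are regular. Such metrics exist by \cite[\S3.3]{Te1}. The framed space $\tilde\cM=\tilde\cM_I$ is then a closed 7-manifold, and $\cM=\tilde\cM/SO(3)$. Near a circle of reductions, $\tilde\cM$ has the form $SO(3)\times_TH$, where $H$ is a complex 2-bundle of weight one over the circle.

For $n=2$ we use (\ref{su2}). As a chart we take a neighborhood of $Z(\sigma)$ in $\tilde\cM$, with $V=\C$ and with $s$ an off-diagonal entry of the holonomy. The function $s$ is defined on all of $\tilde\cM$ and vanishes on $F$. Scaling it to zero shows that, on $\tilde\cM$, $\Th$ differs from $\pm x$ by the differential of a form without periods.

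A connection on each bundle $H$ defines an $SO(3)$-invariant field $\partial$ near the reducible orbits. By Proposition \ref{index}.2 we can take it normalized; the Weyl element exchanges the conditions on the two fixed circles over each circle of reductions. Let $\alpha$ be a closed $SO(3)$-equivariant 4-form which is stationary near these orbits. Integration over the fibres $SO(3)/T=S^2$ gives
\begin{equation}\label{twice}
\la\alpha\ra_I=\pm2\int_{\cM^*}\alpha\ .
\end{equation}

Apply this to $\alpha=p_1(T\tilde\cM)-x^2=p_1(T\cU-V)$. Here $x^2$ is the Pontryagin form of the tangent bundle to the free orbits, up to a stationary exact form. So $\alpha$ descends to the Pontryagin form of a connection on $T\cM^*$ which is basic for the flow of $\partial$ near the reductions.

A neighborhood of a circle of reductions in $\cM$ is the bundle $H/S^1$, with fibre $\C^2/S^1=\R^3$. The flow acts on it through $SO(3)$. The resulting flat connection is also basic, and it extends over the circle. The Chern--Simons form of two basic connections is stationary, so it gives no boundary term. Therefore $\int_{\cM^*}\alpha=3\theta(M)$.

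On the other hand, Propositions \ref{index} and \ref{solve}, with (\ref{qi2}), give
$$\la\alpha\ra_I=\sum_{i,a}\la(\mu_i-x_a)^2\ra_I=\sum_i\la2q_i^2+2q_0\ra_I=8\la q_0\ra_I=0\ .$$
This proves the first statement.

For the second, choose an $SO(3)$-invariant connection on the adjoint universal bundle over $\tilde\cM\times M$ which, near the reducible orbits, is induced by the split connection (\ref{standard}). The forms $\rho_j$ vanish near these orbits. They descend to representatives of the classes $[\rho_j]$. Now use (\ref{twice}) and Proposition \ref{solve}.

For the third, recall that $\cB^*$ classifies families of bundles, and $\cV^*$ classifies such families with a reduction \cite[\S2.1]{Te1}. A homotopy equivalence, which we may take smooth, therefore induces by pull-back a weak equivalence of the pairs $(\cB^*,\cV^*)$. By Corollary \ref{adapted} it preserves the classes $[\rho_j]$ defined by adapted forms. The class $[\cM^*]$ is determined by its boundary and by the vanishing of these three classes on it.
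\qed

\section{The invariants associated with moduli spaces without reductions}

\subsection{A reduced equation for flat connections}

Let $X$ be an arbitrary 4-manifold with a homology orientation. Let $R$ be a compact open subset of ${\rm Hom}(\pi_1(X),SU(2))/SU(2)$ consisting of irreducible representations. Every instanton in the trivial bundle is flat, so $R$ is an isolated compact set of solutions of $F_A^+=0$. It has a virtual class \cite{Br}
$$[R]^{\vir}\in H_{3(b_1-b_+-1)}(R,\Z)\ .$$
It is represented by the nearby solutions of the equation with a small generic holonomy perturbation. The space $R$ depends only on $\pi_1(X)$, but the definition of its class, including the signs, uses the smooth structure.

Suppose that we are given $2k$ classes in $\pi_2(X)$ whose equivariant intersection matrix is the standard hyperbolic one. Represent them by smooth based maps of spheres. For a flat connection $A$, the parallel sections of $\ad_A$ over these spheres define twisted cycles. Their Poincar\'e duals span a subspace
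$$su(2)\otimes\R^{2k}\simeq H_A\subset H^2(X,\ad_A)\ ,$$
on which the cup product is non-degenerate of signature zero. Using the fibre at the base point, we extend these spaces to a bundle $H$, with its quadratic form, over a neighborhood of $R$ in the space of gauge classes of irreducible connections.

Choose an oriented subbundle $P\subset H$ of rank $3k$ on which the form is non-negative. Choose also a smooth gauge equivariant family of linear maps $\Psi_A:P_A\to A^2(\ad)$ such that, when $A$ is flat, $\Psi_A\xi$ is a closed form representing $\xi$. For instance, one can define currents on the spheres by parallel transport and a partition of unity, and smooth them with $e^{-\Delta_A}$. The {\it reduced equation} for $(A,\xi)\in P$ is
\begin{equation}\label{reduced}
(F_A-\Psi_A\xi)^+=0\ .
\end{equation}

\begin{lm}\label{isol} Every solution of (\ref{reduced}) sufficiently close to $R\times\{0\}$ has $F_A=0$ and $\xi=0$. This holds uniformly for compact families of data.
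\end{lm}
\pf Otherwise there are solutions $(A_j,\xi_j)$ with $0<t_j:=\|F_{A_j}\|_{L^2}+|\xi_j|\to0$. Let $K\subset X$ be a compact domain which contains the spheres and the supports of the forms $\Psi\xi$, and within which these forms are dual to the corresponding cycles. (One can take $K=X$.) We may suppose that $A_j$ converges near $K$ to a flat connection $A$, and that $\xi_j/t_j\to\xi$.

The Bianchi identity and (\ref{reduced}) form an overdetermined elliptic system for $F_{A_j}$. So a subsequence of $F_{A_j}/t_j$ converges uniformly on $K$ to a $d_A$-closed form $\eta$.

We claim that $\eta$ vanishes on the twisted cycles carried by the spheres. The pull-back of $A_j$ to such a sphere has curvature $O(t_j)$. Since $S^2$ is simply connected, this pull-back has a connection matrix $a_j$ with $\|a_j\|_{L^2_1}=O(t_j)$, and the corresponding trivializations subconverge to an $A$-parallel one. In these trivializations
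$$\int_{S^2}F_{A_j}=\int_{S^2}a_j\wedge a_j=O(t_j^2)\ .$$
This proves the claim. In particular $\int\la\eta\wedge\Psi_A\xi\ra=0$.

The form $F_{A_j}-\Psi\xi_j$ is anti-selfdual, and $\int_X\la F_{A_j}\wedge F_{A_j}\ra=0$. Therefore
$$t_j^{-2}\|F_{A_j}-\Psi\xi_j\|^2_{L^2(X)}\longrightarrow2\int\la\eta\wedge\Psi_A\xi\ra-\xi\cdot\xi\le0\ .$$
So the limit is zero, and $\eta=\Psi_A\xi$ on $K$. By the claim, $\xi$ is orthogonal to $H_A$, hence $\xi=0$. But then $\|F_{A_j}\|_{L^2}+|\xi_j|=o(t_j)$, a contradiction.
\qed

Thus (\ref{reduced}) defines a class $[R]^{\red}\in H_*(R,\Z)$. The space of choices of $\Psi$ is convex. So is the space of choices of $P$: with respect to a splitting of $H$ into a positive and a negative subbundle, these are the graphs of the linear maps of norm at most 1. Consequently {\it $[R]^{\red}$ depends only on the subspaces $H_A$, on an orientation of their maximal positive subspaces, and on the homology orientation of $X$.}

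\begin{lm}\label{glue} Let $X=M\#k(S^2\times S^2)$, with the obvious $2k$ spheres. Use the same orientation of the positive part of $H^2(k(S^2\times S^2))$ to orient $P$ and to extend the homology orientation of $M$. Then $[R]_X^{\red}=\pm[R]_M^{\vir}$, with a sign depending only on $k$, $b_1(M)$ and $b_+(M)$.
\end{lm}
\pf Let $P$ be spanned by the spheres $S^2\times\{pt\}$. In the $j$-th summand, let $K_j$ be the complement of a ball containing the neck. If the curvature is small on $K_j$, the three lowest Neumann eigenvalues of $\nabla_A^*\nabla_A$ on $\ad|_{K_j}$ are separated from the rest of the spectrum. For flat $A$ their eigensections are the parallel sections. Define $\Psi$ by multiplying these eigensections by a Thom form of the sphere.

Now $\Psi$ depends only on the restriction of $A$ to $K=\bigcup K_j$. The proof of Lemma \ref{isol} uses elliptic estimates only near $K$. So there is $\epsilon>0$, independent of the sizes of the necks, such that every solution of (\ref{reduced}) with $\|F_A\|_{L^2}+|\xi|\le\epsilon$ is flat and has $\xi=0$. The same is true on $S^2\times S^2$ itself. We take $\epsilon$ below the threshold for bubbling. Let $\cal O$ be the set of pairs satisfying this bound whose holonomies, along fixed generators of $\pi_1(M)$, lie in a small closed isolating neighborhood of $R$ which retracts onto $R$.

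Choose a sufficiently small holonomy perturbation $\varpi$ on $M$, supported away from the necks, for which the perturbed moduli space $R_\varpi$ near $R$ is regular. Consider the solutions in $\cal O$ of
$$F_A^++s\,\varpi(A)=(\Psi_A\xi)^+\ ,\qquad 0\le s\le1\ .$$
As the necks shrink, any sequence of them subconverges on $M$ to a solution of $F_A^++s\varpi(A)=0$. On each $S^2\times S^2$ it subconverges to a solution of (\ref{reduced}), which must be trivial. Since $\|F_A\|^2=2\|F_A^+\|^2$ and $\varpi$ is small, the solutions stay away from the boundary of $\cal O$. So for small necks the solution set at $s=1$ represents $[R]^{\red}_X$.

At the trivial connection on $S^2\times S^2$, the map $\xi\mapsto(\Psi\xi)^+$ is an isomorphism onto a complement of the image of $d^+$. The stabilizer of this connection absorbs the gluing parameter. We are thus in the unobstructed case of the gluing theorem for the extended equations on a connected sum \cite[\S\S7.2, 7.3]{DK}. It shows that the solution set at $s=1$ is regular and diffeomorphic to $R_\varpi$, by a map which changes the holonomies arbitrarily little.

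The orientations are compared by the excision isomorphism of determinant lines \cite[\S7.1]{DK}, \cite{D}. This isomorphism is defined over the whole connected space of connections on $M$. Its sign can therefore be computed at the trivial connection, where it depends only on the stated Betti numbers and on $k$.
\qed

\subsection{The Furuta--Ohta invariant}

We need two facts about the Casson--Sullivan invariant ${\rm cs}(h)\in H^3(\,\cdot\,,\Z/2)$ of a homeomorphism $h$ of smooth 4-manifolds. This invariant is additive under composition.
\begin{enumerate}
\item If ${\rm cs}(h)=0$, then $h$ becomes pseudo-isotopic to a diffeomorphism after connected sum with the identity of sufficiently many copies of $S^2\times S^2$ (\cite[\S8.6]{FQ}; see \cite[\S2]{Ga}).
\item Let $\gamma$ be an embedded loop in $M$, with tubular neighborhood $S^1\times D^3$. There is a homeomorphism of $M\#(S^2\times S^2)$, supported in $(S^1\times D^3)\#(S^2\times S^2)$, whose invariant is Poincar\'e dual to $\gamma$. It is obtained by inserting the Cappell--Shaneson--Lee homeomorphism along $\gamma$ \cite[\S3]{Ga}.
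\end{enumerate}

\begin{thry}\label{flat} Let $h:M'\to M$ be a homeomorphism of 4-manifolds which preserves the orientations and the homology orientations. Let $R$ be a compact open set of classes of irreducible $SU(2)$-representations of $\pi_1(M)$, identified by $h$ with such a set for $M'$. Then $[R]^{\vir}_{M'}=[R]^{\vir}_M$.
\end{thry}
\pf Choose a loop $\gamma\subset M$ corresponding to the dual of ${\rm cs}(h)$. Compose the stabilization of $h$ with the homeomorphism of the second fact, and apply the first fact. We obtain a diffeomorphism
$$\Phi:M'\#k(S^2\times S^2)\longrightarrow M\#k(S^2\times S^2)\ .$$
It induces $h_*$ on the fundamental group and on the homology of the first summand. It maps the $2k$ standard classes in $\pi_2$ to combinations of the standard classes. The matrix $L(\gamma)$ of this map is an isometry of the hyperbolic form over the Laurent polynomial ring $\Z[\gamma^{\pm1}]$.

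Hence $\Phi$ identifies the subspaces $H_A$ of the two manifolds. At a representation $\rho$, it changes the orientation of their positive subspaces by the sign $o(L(\ad\rho(\gamma)))$, where $o$ is the character of the split orthogonal group which records this orientation. The function $g\mapsto o(L(g))$ is defined and continuous on the connected group $SO(3)$. It is therefore constant, equal to $o(L(1))^3=o(L(1))$, where $L(1)\in O(k,k)$.

The map $\Phi$ changes the homology orientation of the connected sum by the same sign $o(L(1))$. The two signs cancel, so $\Phi$ preserves $[R]^{\red}$. Now apply Lemma \ref{glue} to both manifolds.
\qed

Under the homological assumptions of Furuta and Ohta, the set $R$ of all irreducible representations is compact, and $\lambda_{FO}=\frac14\deg[R]^{\vir}$ (see \cite{FO}, \cite[\S4]{RS}). We obtain:

\begin{co}\label{FO} The Furuta--Ohta invariant of a $\Z[\Z]$-homology $S^1\times S^3$ depends only on the underlying oriented topological manifold and on the orientation of $H^1(M,\R)$.
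\end{co}

\subsection{Low energy invariants}

\begin{thry}\label{low} Let $M$ be negative definite. Suppose that $c_1(E)$ is, modulo torsion, the sum of the vectors of an orthonormal basis, and that $c_2(E)<0$. Then all the polynomial invariants associated with $E$ vanish.
\end{thry}
\pf We follow \cite[\S3]{FL2}, where $b_+>0$ is assumed in order to exclude reducible instantons. Here they are excluded topologically: a splitting with $c_1(L)=\sum l_ie_i$ has $c_2=\sum l_i(l_i-1)\ge0$.

By the blow-up formula we may replace $M$ by $M\#\bar\P^2$, add the exceptional class to $c_1(E)$, and multiply the given monomial by its $\mu$-class. This preserves the hypotheses and eliminates projectively flat connections. Let $\delta$ be the dimension of the instanton moduli space. For a generic metric, the moduli space with second Chern class $c_2(E)-\ell$ is regular of dimension $\delta-8\ell$ \cite[\S2]{KM}.

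Choose a ${\rm Spin}^c$ structure with Chern class $-c_1(E)$ modulo torsion. The Dirac operator coupled with $E$ has complex index
$$k=\frac14\big(c_1(E)^2-4c_2(E)+b_2(M)\big)=-c_2(E)>0\ .$$
The associated moduli space of $PU(2)$-monopoles has an Uhlenbeck compactification \cite{FL1}, \cite{Te2}, which contains no abelian solutions. For generic parameters, the solutions with non-zero spinor at level $\ell$ form an oriented manifold of dimension $\delta+2k-6\ell$ \cite{F}, \cite{Te2}. The circle of scalars modulo $\pm1$ acts freely on it.

Represent the factors of a monomial of degree $\delta$ by cycles in general position in $M$. The usual representative of the $\mu$-class of a cycle of codimension $j$ has codimension $j$. It is defined at all ideal solutions with no ideal point on this cycle, and we choose it transverse on every stratum. Cut the circle quotient by these representatives, and by $k-1$ generic sections of the line bundle associated with the circle action. This line bundle is defined wherever the spinor is non-zero. We obtain an oriented 1-manifold.

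Placing an ideal point on some of the cycles costs at least as many dimensions as it releases. So at level $\ell\ge1$ the closure of our 1-manifold lies in strata of dimension at most $1-2\ell$ when the spinor is non-zero, and at most $-4\ell$ when it is zero. These strata are empty. All the ends are therefore at the finitely many instantons counted by the invariant. Each of them has multiplicity $2^{k-1}$ \cite[\S3]{FL2}. Hence the invariant vanishes.
\qed

\section{Appendix}

We prove Proposition \ref{index}. In ordinary equivariant cohomology its first statement is the index theorem for families combined with the K\"unneth formula. We have to control the periods of the two transgression forms.

\subsection{The transgression in the index theorem}

Stabilize the family $\delta_A$ over $\cU$ by an equivariant map from a trivial bundle $V'$, whose weights are roots or zero, so that it becomes surjective. Let ${\rm Ker}$ be its kernel bundle. We cancel the framing directions against the holonomy equation, using the left trivialization of the tangent bundle of $U(r)$. This gives a stable isomorphism
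$$T\cU-V\simeq\R+{\rm Ker}-V'\ ,$$
which is canonical up to homotopy.

The local index theorem for families provides an $\eta$-form whose differential is
$$\ph({\rm Ker}-V')-\int_M(-2+\Omega)\wedge\ch({\rm End}\,\E)\ .$$
Here $\Omega$ is a 4-form on $M$ with integral $b_1-b_+-1=0$. See \cite{BC}, \cite[Chapters 9, 10]{BGV} and, for stabilized families, \cite[\S7]{FrL}. This form is an integral of heat kernel supertraces. It commutes with base change, it is additive, and it is multiplied by $e^{c_1}$ when the family is twisted by a line bundle with connection on the base. Applying it to the Borel construction we obtain an equivariant form.

Add to it the term given by a fixed primitive of $\Omega$. Add also the Chern--Simons forms needed to pass to our connection on $T\cU$ and to a standard connection on $\E$. Keeping the degrees congruent to 3 modulo 4, we obtain a form $\eta$ with
\begin{equation}\label{eta}
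d_\T\eta=\ph(T\cU-V)-1+2\int_M\ch(\E)\wedge\ch(\E^\vee)\ .
\end{equation}
Along a circle of $F$ all these objects split according to the weights. The period of $\eta$ is therefore
$$\sum_{a<b}c_{ab}\sinh(x_a-x_b)\ ,$$
where the real number $c_{ab}$ depends only on the parts of weight $\pm(x_a-x_b)$.

We call $\partial$ {\it normalized} if all the $c_{ab}$ vanish on all circles. Adding $ic\,dt$ to the connection on a non-zero summand of $\nu$ of weight $x_a-x_b$ changes $c_{ab}$ by a non-zero multiple of $c$, and changes no other coefficient. This proves existence and the second statement of the proposition. For a normalized field, the right hand side of (\ref{eta}) vanishes in $\cH$.

On a fixed chart, any two normalized systems of choices can be joined by a path of such systems: take an arbitrary path and correct the connection on $\nu$ as above. The tautological forms are constant on $F\times[0,1]$, so the proof of Lemma \ref{stat} applies with this parameter. Stokes' formula on $\cU\times[0,1]$ shows that $\la\cdot\ra_I$ does not change.

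Any two charts have a common enlargement. If $V$ is enlarged by $V''$, the old chart is the regular zero set of the $V''$-component of $s$. The product connection on $\nu\oplus V''$ is again normalized, and integration of the Thom form of $V''$ recovers the old integral. Finally, if $\sigma$ is constant and all choices are independent of $t$, then $\eta$ has no $dt$-component. This proves the third statement.

\subsection{The transgression in the K\"unneth formula}

Let $\Delta$ be the current of integration over the diagonal of $M\times M$. Let $\Delta'$ be the homologous current given by
$$\Delta'(\alpha\boxtimes\beta)=\alpha(*)\int_M\beta+\beta(*)\int_M\alpha-\sum_{i=1}^2\int_M\alpha\,\omega_i\int_M\beta\,\omega_i
+\int_\gamma\alpha\int_M\varphi\,\beta+\int_M\alpha\,\varphi\int_\gamma\beta\ .$$
The difference $\Delta-\Delta'$ vanishes on $\alpha\boxtimes\beta$ whenever one factor is $\varphi$ or $\omega_i$, even if the other factor is not closed. Write $\Delta-\Delta'=\partial\Lambda$. Adding multiples of $\gamma\times M$ and $M\times\gamma$, we may suppose that $\Lambda$ vanishes on $\varphi\boxtimes{\rm vol}$ and ${\rm vol}\boxtimes\varphi$.

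Apply these currents to $\ch(\E)\boxtimes\ch(\E^\vee)$. By (\ref{standard}), the periods of the form obtained from $\Lambda$ are combinations of the values of $\Lambda$ on the forms
$$\varphi\boxtimes(\omega_i\wedge\omega_j)\ ,\qquad(\varphi\wedge\omega_i)\boxtimes\omega_j$$
and on their transposes. Now $\varphi\wedge\omega_i$ is exact, and $\omega_i\wedge\omega_j$ is a multiple of ${\rm vol}$ plus an exact form. So all these values vanish. Therefore we may replace $\Delta$ by $\Delta'$ when computing in $\cH$.

The restriction of $\ch(\E)$ to $*$ has the class $\Pi=\sum_ae^{x_a}$. The form $\int_\gamma\ch(\E)$ is cohomologous to $\pm\sum_an_ae^{x_a}dt$, and $Y$ vanishes on $F$. Hence the last two terms of $\Delta'$ give elements of $\cN$. Let a bar denote multiplication by $(-1)^k$ in degree $2k$. We obtain
$$\int_M\ch(\E)\wedge\ch(\E^\vee)\equiv\Pi\bar X+\bar\Pi X+\sum_{i=1}^2C_i\bar C_i\quad{\rm mod}\ \cN\ .$$
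Modulo $\cN$ one has $C_i\equiv e^{\mu_i}$ for $i\in I$, $C_i\equiv0$ for $i\notin I$, and $X\equiv-\frac12\sum_{i\in I}e^{\mu_i}$. Substituting in (\ref{eta}) gives the first statement of Proposition \ref{index}.
\qed

\end{document}
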